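# Hadamard Quotients and Roots of Rational Series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that if the pointwise quotient of two functions computed by weighted automata is integer valued, then it too is computed by a weighted automaton. This answers a 1992 question of Allouche and Shallit on $k$-regular sequences. We prove the analogous statement for $d$-th roots, and we show that it is decidable whether a given quotient is computed by a weighted automaton. The proofs rest on a structural result: in characteristic zero, every finitely generated matrix monoid has a Zariski-dense subset that is the image of a bounded regular language.

## 1 Introduction

**Linear Recurrences.** Linear recurrence sequences are closed under termwise sums and products. Two conjectures of Pisot, both now theorems, say that the inverse operations can fail only for visible arithmetic reasons. The *Hadamard quotient theorem* states that an integer-valued quotient of two linear recurrence sequences is again such a sequence. It was announced by Pourchet and proved by van der Poorten [18]; see Rumely [17] for a full account. The *$d$-th root theorem* of Zannier [19] states that a linear recurrence sequence consisting of $d$-th powers is the $d$-th power of a linear recurrence sequence.

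**Rational Series.** The noncommutative counterpart of a linear recurrence sequence is a *rational series*, that is, a function on words computed by a weighted automaton [7]. Applying an integer rational series to the base-$k$ digits of a number gives the *$k$-regular sequences* of Allouche and Shallit [2, 3]. Examples include the sum of digits, Stern's sequence, and the cost functions of many divide-and-conquer algorithms.

**The Quotient Problem.** Among the open problems in [2] is the following. Let $S$ and $T$ be $k$-regular, with $T(n)$ nonzero and $S(n)/T(n)$ an integer for every $n$. Must $S/T$ be $k$-regular?

To our knowledge this question has remained open, as has its counterpart for rational series over two or more letters. The case of numerator $1$ follows from the theorem of Bell and Smertnig on Pólya series [5]. That theorem, and its extension to invertible automata by Puch and Smertnig [16], concern series whose values are built from a finitely generated multiplicative group, whereas the denominator here is arbitrary. Corvaja and Zannier [10] and Ferretti and Zannier [13] have strengthened the two one-letter theorems. Corvaja [9] has carried the root theorem, in the form of a Hilbert irreducibility theorem, over to linear algebraic groups. That work concerns invertible matrices, while the matrices of a weighted automaton may be singular.

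**Main Contribution.** We prove both of Pisot's conjectures for rational series over any finite alphabet (Corollary 9), and thereby answer the question of Allouche and Shallit affirmatively (Corollary 10).

The arithmetic comes entirely from the one-letter theorems. What we add is a local-to-global principle: a quotient of rational series is rational if and only if it is linear recurrent along every sequence of words $uv^nw$ (Theorem 7), and similarly for roots (Theorem 8). This principle also makes it decidable whether a quotient is rational, and whether all values of a weighted automaton are perfect squares (Corollary 11).

Behind the principle is Theorem 15. It says that each irreducible component of the Zariski closure of a finitely generated matrix monoid is the closure of a single family of products $u_0v_1^{n_1}u_1\cdots v_m^{n_m}u_m$.

**Matrix Semigroups.** Our proof of Theorem 15 adapts the method by which Hrushovski, Ouaknine, Pouly and Worrell [14] compute the Zariski closure of a matrix semigroup. From them we take the induction on rank, the graph of rank-preserving products, and the use of pseudo-inverses to reduce a strongly connected component to a group. We run the method on irreducible families of products instead of individual matrices, which lets us keep track of the words that produce each component.

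The group case uses the dimension argument of Derksen, Jeandel and Koiran [12]. Taking irreducible components as the states of an automaton is an idea of Bell and Smertnig [5, 6], who use the linear Zariski topology. Pumping factors of stable rank inside a Zariski closure also appears in [1].

**Two-Way Automata.** Anselmo and Bertoni [4] used Hadamard quotients to describe two-way probabilistic automata. Dando and Lombardy [11] showed that the behaviour of a valid two-way automaton with rational weights is effectively a quotient of rational series. Corollary 11(a) therefore decides whether such an automaton is equivalent to a one-way weighted automaton.

## 2 Two Illustrative Examples

Our first example shows the method on a quotient that is easy to find by hand. For $w=a^{n_1}\#\cdots\#a^{n_m}$, put
$$f(w)=\prod_i\,(4^{n_i+1}-1),\qquad g(w)=\prod_i\,(2^{n_i+1}-1).$$
Both series are computed by the following linear updates, starting from $(x_1,x_2,y_1,y_2)=(2,1,4,1)$:
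$$a:\ (2x_1,\,x_2,\,4y_1,\,y_2),\qquad \#:\ (2x,\,x,\,4y,\,y).$$
Here $x=x_1-x_2$ is the current value of $g$, and $y=y_1-y_2$ is that of $f$.

Along the words $(a^k\#)^n$ the quotient $h=f/g$ grows like $(2^{k+1}+1)^n$. As $k$ varies, no finitely generated group contains all these growth rates. So it is not evident that the recurrences for different loops fit into one automaton.

Now observe that all reachable vectors lie on the irreducible hypersurface $x_1^2y_2=x_2^2y_1$. The words $u=\#^i(a\#)^ja^n$ reach the vectors
$$(3^j2^{n+1},\ 3^j,\ 3^i15^j4^{n+1},\ 3^i15^j),$$
which are Zariski dense in it. For any fixed suffix $v$, the value $h(uv)$ is a linear combination of $3^i5^j2^n$ and $3^i5^j$. Any three suffixes therefore satisfy a linear relation on these prefixes. With denominators cleared, the relation is a polynomial identity on the hypersurface, so it holds for *all* prefixes. The matrix $(h(uv))_{u,v}$ thus has rank at most two, and $h$ is rational.

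Our second example is $f(w)=(|w|_a-|w|_b)^2$. Its nonnegative square root is linear recurrent along every sequence $uv^nw$. Yet that root is not rational, because the matrix $(|i-j|)_{i,j}$ has infinite rank. So the local-to-global principle is false for arbitrary functions, and a root theorem must choose signs coherently.

## 3 Mathematical Background

Throughout, $K$ is a field of characteristic zero, $\Omega$ is its algebraic closure, $\Sigma$ is a finite alphabet, and $\mathbb N_+=\{1,2,\dots\}$.

### 3.1 Rational Series

A function $f:\Sigma^*\to K$ is *$K$-rational* if $f(w)=\alpha\varphi(w)\beta$ for a monoid morphism $\varphi:\Sigma^*\to M_N(K)$, a row vector $\alpha$ and a column vector $\beta$. Finitely many series can be represented with the same $\alpha$ and $\varphi$. For all words $u,v,w$, the sequence $f(uv^nw)$ is a linear recurrence sequence (LRS).

We use the following standard facts [7].

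- Rational series are effectively closed under pointwise sums and products. They include all functions computed by deterministic automata with outputs on states. Over $\mathbb Q$ it is decidable whether a rational series is zero.
- An $\Omega$-rational series is $L$-rational for some finite extension $L/K$, and its coordinates in a $K$-basis of $L$ are $K$-rational. Taking the coordinate of $1$ gives a $K$-rational series that agrees with the original wherever the latter has its value in $K$.
- A $\mathbb Q$-rational series with integer values has a representation with integer entries.
- An integer sequence $S$ is $k$-regular if and only if $w\mapsto S([w]_k)$ is rational, where $[w]_k$ is the number with digits $w$. If $h$ is an integer rational series, then its values on the canonical base-$k$ expansions form a $k$-regular sequence.

### 3.2 Exponential Polynomials

The two arithmetic results that we need are as follows.

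**Theorem 1** ([18, 17]). *Let $R$ be a finitely generated subring of $K$. Let $(a_n)$ and $(b_n)$ be LRS over $K$ with $a_n/b_n\in R$ whenever $b_n\ne0$. Then some LRS over $K$ equals $a_n/b_n$ whenever $b_n\neq0$.*

**Theorem 2** ([19]). *Let $K$ be a number field and $(a_n)$ an LRS over $K$ whose terms are all $d$-th powers in $K$. Then $a_n=c_n^d$ for some LRS $(c_n)$ over $\Omega$.*

Let $\Lambda\subseteq\Omega^\times$ be a finitely generated torsion-free group. Write $E(\Lambda)$ for the ring of functions $n\mapsto\sum_{\lambda\in\Lambda}p_\lambda(n)\lambda^n$ on $\mathbb N_+$, where the sum is finite and the $p_\lambda$ are polynomials over $\Omega$. The $p_\lambda$ are determined by the values at large $n$. A basis of $\Lambda$ therefore identifies $E(\Lambda)$ with a ring $\Omega[t,\xi_1^{\pm1},\dots,\xi_s^{\pm1}]$, which is a unique factorisation domain.

**Lemma 3.** *Let $F,G\in E(\Lambda)$ and let $(c_n)$ be an LRS over $\Omega$.*

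1. *If $G\ne0$, and $F(n)=G(n)c_n$ whenever $G(n)\neq0$, then $G$ divides $F$ in $E(\Lambda)$.*
2. *If $F(n)=c_n^d$ for all $n\ge 1$, then $F$ is a unit times a $d$-th power in $E(\Lambda)$.*

*Proof.* For large $n$, the sequence $c_n$ is an exponential polynomial with roots in a finitely generated group $\Lambda'\supseteq\Lambda$. Choose $b\geq1$ such that the group $\Lambda'^{\,b}$ of $b$-th powers is torsion-free. The substitution $n\mapsto bn$ is an isomorphism $E(\Lambda)\to E(\Lambda^b)$. After making this substitution, we may assume that $\Lambda'$ is torsion-free and that $c_n=H(n)$ for large $n$, with $H\in E(\Lambda')$.

In case 1 we have $G(F-GH)=0$, so $F=GH$. Deleting from $H$ the terms whose roots are outside $\Lambda$ preserves this equation.

In case 2 we have $F=H^d$, and we may assume $H\neq0$. A character $\chi:\Lambda'/\Lambda\to\Omega^\times$ acts on $E(\Lambda')$ as the automorphism that multiplies the term with root $\lambda$ by $\chi(\lambda)$. It fixes $H^d$, so it multiplies $H$ by a scalar. Characters separate the cosets of $\Lambda$, so all roots of $H$ lie in one coset $\lambda\Lambda$. Hence $H=\lambda^nH_0$ with $H_0\in E(\Lambda)$, and $F=(\lambda^d)^nH_0^d$ with $\lambda^d\in\Lambda$. ∎

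A tensor product $E=E(\Lambda_1)\otimes\cdots\otimes E(\Lambda_m)$ is a ring of functions on $\mathbb N_+^m$. It is again a polynomial ring with some variables inverted, and its variables fall into $m$ blocks. Fixing all arguments except the $i$-th gives a homomorphism $E\to E(\Lambda_i)$, which we call a *slice*.

**Lemma 4.** *Let $F,G\in E$ be nonzero and let $p$ be a prime of $E$. There are a slice $\sigma:E\to E(\Lambda_i)$ and a prime $p'$ of $E(\Lambda_i)$ such that $\sigma(F)$ and $\sigma(G)$ are nonzero, and the multiplicities of $p'$ in them equal those of $p$ in $F$ and $G$ respectively.*

*Proof.* Write $F=p^aF_1$ and $G=p^bG_1$, where $p$ does not divide $Q=F_1G_1$.

Since $p$ is not a unit, we can choose a variable $\xi$ such that $p$ remains a non-unit when all nonzero elements free of $\xi$ are inverted. Namely, take a non-inverted variable that occurs in $p$ if there is one, and otherwise a variable whose exponent differs between two monomials of $p$. Let $\xi$ belong to block $i$.

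The localised ring is a principal ideal domain, in which $p$ is prime and divides neither $Q$ nor $\partial p/\partial\xi$. Hence
$$A\,p+B\,Q\,\frac{\partial p}{\partial \xi}=c \tag{1}$$
for some $A,B\in E$ and some nonzero $c\in E$ free of $\xi$.

Multiply $c$ by all nonzero coefficients of $p$, viewed as a Laurent polynomial in $\xi$. The product is nonzero at some point of $\mathbb N_+^m$. Let $\sigma$ be the slice in direction $i$ through that point. The same powers of $\xi$ occur in $\sigma(p)$ as in $p$. So $\sigma(p)$ has a prime factor $p'$ that divides no nonzero element free of $\xi$, and in particular does not divide $\sigma(c)$. By (1), $p'$ divides neither $\sigma(Q)$ nor $\partial\sigma(p)/\partial\xi$. It therefore has multiplicity one in $\sigma(p)$ and multiplicity zero in $\sigma(F_1)$ and $\sigma(G_1)$. ∎

### 3.3 Algebraic Geometry

All closures are Zariski closures over $\Omega$, and $\Omega[C]$ is the coordinate ring of a variety $C$. We use the following facts [8, 12].

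- Products and polynomial images of irreducible sets are irreducible.
- Finitely many nonempty open subsets of an irreducible set have dense intersection.
- A nonempty closed subsemigroup of a linear algebraic group is a subgroup.
- The identity component $G^\circ$ of a linear algebraic group $G$ has finitely many cosets, each open in $G$.

The *rank* of an irreducible set of matrices is the largest rank of its elements. It is attained on a dense open subset. We also use Frobenius's inequality
$$\operatorname{rk}(abc)\ge\operatorname{rk}(ab)+\operatorname{rk}(bc)-\operatorname{rk}(b).$$

Finally, a homomorphism from a commutative ring to an algebraically closed field extends to every integral extension of that ring.

### 3.4 Patterns

Fix a morphism $\varphi:\Sigma^*\to M_N(\Omega)$. Call a word $v$ *neat* if $\varphi(v)$ and $\varphi(v)^2$ have the same rank, and the nonzero eigenvalues of $\varphi(v)$ generate a torsion-free group $\Lambda_v$. In that case the Jordan form shows that the entries of $n\mapsto\varphi(v)^n$ belong to $E(\Lambda_v)$.

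**Lemma 5.** *There is $e\geq1$ such that $v^e$ is neat for every word $v$.*

*Proof.* The entries of $\varphi$ lie in a finitely generated field $K_0$. The eigenvalues of any one $\varphi(v)$ lie in an extension of $K_0$ of degree at most $N!$. The algebraic numbers in $K_0$ form a number field, so the roots of unity in all such extensions have bounded order. Take $e\ge N$ divisible by all these orders. ∎

A *pattern* is a family of words
$$\pi(\boldsymbol n)=u_0v_1^{n_1}u_1\cdots v_m^{n_m}u_m\qquad(\boldsymbol n\in\mathbb N_+^m),$$
where $m\ge0$ and every $v_i$ is neat. Put $E_\pi=E(\Lambda_{v_1})\otimes\cdots\otimes E(\Lambda_{v_m})$. The *pattern variety* $Z_\pi$ is the closure of $\{\varphi(\pi(\boldsymbol n)):\boldsymbol n\in\mathbb N_+^m\}$.

Evaluation along $\pi$ embeds $\Omega[Z_\pi]$ in the domain $E_\pi$, so $Z_\pi$ is irreducible. Concatenating patterns shows that $\overline{PQ}$ is a pattern variety whenever $P$ and $Q$ are.

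## 4 Quotients and Roots of Rational Series

In this section we derive the results on series from Theorem 15. That theorem is proved in Sections 5 and 6, which do not depend on the present section.

### 4.1 An Automaton on Components

Let $f(w)=\alpha\varphi(w)\beta$ and $g(w)=\alpha\varphi(w)\gamma$, and let $X=\overline{\varphi(\Sigma^*)}$. For each word $v$ define linear functions on $X$ by
$$f_v(x)=\alpha x\varphi(v)\beta,\qquad g_v(x)=\alpha x\varphi(v)\gamma.$$
Then $f_v(\varphi(u))=f(uv)$, and likewise for $g$.

Choose an irreducible component $C_0$ of $X$ that contains the identity matrix $I$. For each component $C$ and letter $a$, the set $C\varphi(a)$ is irreducible, so we can choose a component $C\cdot a$ that contains it. These choices define a deterministic automaton whose state $C(u)$ after reading $u$ contains $\varphi(u)$. Right multiplication by $\varphi(a)$ induces a homomorphism
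$$\tau_{C,a}:\Omega[C\cdot a]\to\Omega[C],\qquad f_v\mapsto f_{av},\quad g_v\mapsto g_{av}.$$

**Lemma 6.** *Suppose that for each component $C$ we have a finite-dimensional $\Omega$-vector space $W_C$, a vector $r_C\in W_C$, and linear maps $\theta_{C,a}:W_{C\cdot a}\to W_C$ for $a\in\Sigma$. Let $\theta_0:W_{C_0}\to\Omega$ be linear. Then*
$$h(a_1\cdots a_\ell)=\theta_0\,\theta_{C_0,a_1}\cdots\theta_{C_{\ell-1},a_\ell}\,r_{C_\ell},\qquad\text{where } C_j=C(a_1\cdots a_j),$$
*is an $\Omega$-rational series.*

*Proof.* Let the letter $a$ act on $\bigoplus_CW_C$ by $(z_C)_C\mapsto(\theta_{C,a}z_{C\cdot a})_C$. Take the vector $(r_C)_C$ and the functional $(z_C)_C\mapsto\theta_0z_{C_0}$. ∎

By Theorem 15, each component $C$ equals $Z_\pi$ for some pattern $\pi$. We fix one such pattern, write $E_C=E_\pi$, and regard $\Omega[C]$ as a subring of $E_C$. Two observations will be used.

- **(A)** As elements of $E_C$, the functions $f_v$ and $g_v$ are $\boldsymbol n\mapsto f(\pi(\boldsymbol n)v)$ and $\boldsymbol n\mapsto g(\pi(\boldsymbol n)v)$. So each slice takes them to sequences $f(uv_i^nw)$ and $g(uv_i^nw)$, for some $u,w$ and a neat word $v_i$.
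- **(B)** Every $f_v$ and $g_v$ is a linear combination of the $N^2$ matrix coordinates. So there is $\Delta$, independent of $v$, such that all exponents occurring in these elements of $E_C$ lie in $[-\Delta,\Delta]$.

### 4.2 Quotients

**Theorem 7.** *For $K$-rational series $f$ and $g$ the following are equivalent.*

1. *Some $K$-rational series equals $f/g$ wherever $g$ is nonzero.*
2. *For all words $u,v,w$, some LRS over $\Omega$ equals $f(uv^nw)/g(uv^nw)$ whenever the denominator is nonzero.*
3. *For all words $u,v,w$ with $v$ neat, the element $g(uv^nw)$ of $E(\Lambda_v)$ is zero or divides $f(uv^nw)$.*

*Proof.* Clearly 1 implies 2, and 2 implies 3 by Lemma 3. Assume 3.

*The spaces.* Let $C$ be a component and $v$ a word with $g_v\ne0$ in $\Omega[C]$. We claim that $g_v$ divides $f_v$ in $E_C$. If not, some prime has larger multiplicity in $g_v$ than in $f_v\neq0$. By Lemma 4 the same happens in a slice, which by (A) contradicts 3.

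So $q_{C,v}=f_v/g_v$ lies both in the fraction field of $\Omega[C]$ and in $E_C$. The highest and lowest exponents of a variable are additive under multiplication. By (B), all exponents in $q_{C,v}$ therefore lie in $[-2\Delta,2\Delta]$. Hence the span $W_C$ of all the $q_{C,v}$ is finite-dimensional.

*The maps.* Let $C'=C\cdot a$. The homomorphism $\tau_{C,a}$ extends to the localisation of $\Omega[C']$ at the elements outside its kernel, with values in the fraction field of $\Omega[C]$. Whenever $g_{av}\neq0$ in $\Omega[C]$, this extension is defined at $q_{C',v}$ and sends it to $q_{C,av}$. Restrict it to the span of these $q_{C',v}$, and then extend it arbitrarily to a linear map $\theta_{C,a}:W_{C'}\to W_C$.

In the same way, evaluation at $I$ gives a linear functional $\theta_0$ with $\theta_0(q_{C_0,v})=f(v)/g(v)$ whenever $g(v)\ne0$. Put $r_C=q_{C,\varepsilon}$ if this is defined, and $r_C=0$ otherwise. Let $h$ be the series of Lemma 6.

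*Correctness.* Let $w=a_1\cdots a_\ell$ satisfy $g(w)\neq0$, and put $w_j=a_{j+1}\cdots a_\ell$. The function $g_{w_j}$ takes the value $g(w)$ at $\varphi(a_1\cdots a_j)\in C_j$, so it is nonzero in $\Omega[C_j]$. Downward induction on $j$ now gives
$$\theta_{C_j,a_{j+1}}\cdots\theta_{C_{\ell-1},a_\ell}\,r_{C_\ell}=q_{C_j,w_j}.$$
Taking $j=0$ and applying $\theta_0$, we get $h(w)=f(w)/g(w)$. These values lie in $K$, so by Section 3.1 we can replace $h$ by a $K$-rational series. ∎

### 4.3 Roots

**Theorem 8.** *Let $f$ be $K$-rational and $d\geq1$. Suppose that for all words $u,v,w$ the sequence $f(uv^nw)$ is the $d$-th power of an LRS over $\Omega$. Then $f=h^d$ for an $\Omega$-rational series $h$. If, in addition, every value of $f$ is a $d$-th power in $K$, then $h$ can be taken $K$-rational.*

*Proof.* *The spaces.* Let $C$ be a component. By (A) and Lemmas 3 and 4, every prime of $E_C$ divides a nonzero $f_v$ with multiplicity divisible by $d$. So $f_v$ is a unit times a $d$-th power.

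Let $\widetilde E_C$ be obtained from $E_C$ by adjoining a $d$-th root of each inverted variable. Every unit of $E_C$ is a scalar times a monomial in those variables, so each polynomial $Y^d-f_v$ splits over $\widetilde E_C$. Let $W_C$ be the span of the roots of all these polynomials. By (B), their exponents lie in $\frac1d\mathbb Z\cap[-\Delta,\Delta]$, so $W_C$ is finite-dimensional.

*The maps.* Let $S_C$ be the subring of $\widetilde E_C$ generated by $\Omega[C]$ and $W_C$. It is integral over $\Omega[C]$. So $\tau_{C,a}$ extends to a homomorphism from $S_{C\cdot a}$ to an algebraic closure of the fraction field of $\widetilde E_C$. The extension sends each $d$-th root of $f_v$ to a $d$-th root of $f_{av}$, and every such root lies in $W_C$. It therefore restricts to a linear map $\theta_{C,a}:W_{C\cdot a}\to W_C$.

Likewise, evaluation at $I$ extends to a homomorphism $S_{C_0}\to\Omega$, which restricts to a functional $\theta_0$. Let $r_C\in W_C$ be any $d$-th root of $f_\varepsilon$, and let $h$ be the series of Lemma 6.

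*Correctness.* For $w=a_1\cdots a_\ell$, downward induction shows that $\theta_{C_j,a_{j+1}}\cdots\theta_{C_{\ell-1},a_\ell}r_{C_\ell}$ is a $d$-th root of $f_{a_{j+1}\cdots a_\ell}$. Hence $h(w)^d=f_w(I)=f(w)$.

*Descent to $K$.* Suppose that every $f(w)$ is a $d$-th power in $K$. Choose a finite extension $L/K$ over which $h$ is rational and which contains all $d$-th roots of unity $\zeta$. Every value of $h$ lies in one of the $K$-lines $\zeta K\subseteq L$.

Apply the construction of Section 4.1 to a common representation of the $K$-coordinates of $h$. The coordinates define a linear map that sends the closure of the monoid into the union of these lines, extended to $\Omega$. Each irreducible component $C$ is sent into a single line, say that of $\zeta_C$. Then $w\mapsto\zeta_{C(w)}^{-1}h(w)$ is rational, has values in $K$, and has $d$-th power $f$. ∎

### 4.4 Arithmetic and Algorithmic Consequences

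**Corollary 9.** *Let $f$ and $g$ be $K$-rational series.*

- *(a) Suppose that the values $f(w)/g(w)$, for $g(w)\ne0$, lie in a finitely generated ring. Then some $K$-rational series equals $f/g$ wherever $g$ is nonzero.*
- *(b) Suppose that $K$ is a number field and every value of $f$ is a $d$-th power in $K$. Then $f$ is the $d$-th power of a $K$-rational series.*

*Proof.* Theorem 1 verifies condition 2 of Theorem 7. Theorem 2 verifies the hypothesis of Theorem 8. ∎

**Corollary 10.** *Let $S$ and $T$ be $k$-regular integer sequences. If $T(n)$ is nonzero and divides $S(n)$ for every $n$, then $S/T$ is $k$-regular. If every $S(n)$ is a $d$-th power of an integer, then $S$ is the $d$-th power of a $k$-regular sequence.*

*Proof.* Apply Corollary 9, with $K=\mathbb Q$, to $S([w]_k)$ and $T([w]_k)$. In both cases the resulting series has integer values, so it defines a $k$-regular sequence by Section 3.1. ∎

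**Corollary 11.** *Given $\mathbb Q$-rational series $f,g$ and $d\ge1$, one can decide:*

- *(a) whether some rational series equals $f/g$ wherever $g$ is nonzero;*
- *(b) whether every value of $f$ is a $d$-th power in $\mathbb Q$;*
- *(c) under the promise that $g$ has no zeros, whether $f/g$ is integer valued.*

*Proof.* In each case we run two searches in parallel, exactly one of which succeeds.

For (a), enumerate $\mathbb Q$-rational series $h$ and test whether $g\cdot(f-gh)=0$. In parallel, look for a triple $u,v,w$ that violates condition 3 of Theorem 7. Each triple can be tested. The multiplicative relations among given algebraic numbers are computable [15], so we can check that $v$ is neat and find a basis of $\Lambda_v$. What remains is a division of Laurent polynomials over a number field.

For (b), look for a $\mathbb Q$-rational $h$ with $h^d=f$, and for a value of $f$ that is not a $d$-th power. For (c), look for a representation with integer entries of a series $h$ with $f=gh$, and for a non-integer value of $f/g$. Corollary 9 shows that these searches are exhaustive. ∎

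## 5 Dense Patterns in a Matrix Group

Let $z\in M_N(\Omega)$ satisfy $\operatorname{rk}z=\operatorname{rk}z^2=r\ge1$. Write $H_z$ for the set of matrices with the same kernel and image as $z$. The kernel and image are complementary, so in a suitable basis $H_z$ consists of the matrices $\begin{pmatrix}c&0\\0&0\end{pmatrix}$ with $c\in\mathrm{GL}_r(\Omega)$. In particular, $H_z$ is a linear algebraic group.

The next result does not assume finite generation.

**Proposition 12.** *Let $V\subseteq\Sigma^*$ be a nonempty subsemigroup with $\varphi(V)\subseteq H_z$. Then the closure of $\varphi(V)$ in $M_N(\Omega)$ is a finite union of pattern varieties.*

*Proof.* Let $G$ be the closure of $\varphi(V)$ in $H_z$. It is a group. Take $e$ from Lemma 5, and for $v\in V$ let $T_v$ be the closure in $H_z$ of $\{\varphi(v^e)^n:n\geq1\}$. This is an irreducible closed subsemigroup of $G$, and hence a subgroup.

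Choose $v_1,\dots,v_s\in V$ so that the closure $T$ of $T_{v_1}\cdots T_{v_s}$ in $H_z$ has the largest possible dimension. The set $T$ is irreducible and contains the identity of $H_z$, so $T\subseteq G^\circ$. For each $v\in V$, the closure of $TT_v$ is irreducible and contains $T$, so it equals $T$. In particular $\varphi(v)^e\in T$.

By density, $x^e\in T$ for all $x\in G$. The map $x\mapsto x^e$ on $G^\circ$ has differential $e\cdot\mathrm{id}$ at the identity. In characteristic zero it is therefore dominant, and so $T=G^\circ$.

Each coset of $G^\circ$ is open in $G$ and hence meets $\varphi(V)$. Thus $G=\bigcup_j\varphi(u_j)T$ for finitely many words $u_j\in V$. The patterns $u_j(v_1^e)^{n_1}\cdots(v_s^e)^{n_s}$ are as required. ∎

## 6 Dense Patterns in a Finitely Generated Matrix Monoid

We argue by induction on rank. For the induction to go through, we allow the generators to be pattern varieties instead of single matrices.

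Let $\mathcal B$ be a finite nonempty set of pattern varieties, and let $r\geq1$ be the largest rank of a member. Write $S(\mathcal B)$ for the closure of the semigroup generated by the union of $\mathcal B$. This closure is itself a semigroup.

### 6.1 A Graph of Pattern Varieties

Define a finite directed graph whose vertices are the members of $\mathcal B$ of rank $r$. There is an edge $P\to Q$ when $\overline{PQ}$ has rank $r$. A *path* is a nonempty sequence of vertices in which consecutive terms are joined by edges. Its *product* is the set $P_1\cdots P_m$.

**Proposition 13.** *The products of all paths are covered by finitely many pattern varieties contained in $S(\mathcal B)$.*

A path passes through at most $|\mathcal B|$ strongly connected components, each in one contiguous stretch. Pattern varieties contained in $S(\mathcal B)$ are closed under taking closures of products. It is therefore enough to treat paths inside a single strongly connected component. If that component has no edge, its only path is a single vertex. The remaining case is the subject of the next subsection.

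### 6.2 Reducing a Component to a Group

Fix a strongly connected component that has an edge. Choose a closed walk $Q_1\to\cdots\to Q_\ell\to Q_1$, with $\ell\ge2$, that visits all of its vertices.

On the irreducible set $Q_1\times\cdots\times Q_\ell$, each condition $\operatorname{rk}(q_iq_{i+1})=r$ (indices modulo $\ell$) defines a nonempty open set. Images of words are dense in each $Q_i$. So we can choose images of words $q_i\in Q_i$ that satisfy all these conditions. By Frobenius's inequality, every power of $z=q_1\cdots q_\ell$ has rank $r$.

Let $V=\{w:\varphi(w)\in S(\mathcal B)\cap H_z\}$, and let $G$ be the closure of $\varphi(V)$ in $H_z$. This is a group contained in $S(\mathcal B)$. For each vertex $P$ of the component, fix an index $i$ with $P=Q_i$ and put
$$x_P=z\,q_1\cdots q_{i-1},\qquad y_P=q_{i+1}\cdots q_\ell\,z.$$
Both matrices are images of words and lie in $S(\mathcal B)$. Any matrix $x_Pby_Q$ of rank $r$ has the same kernel and image as $z$, so it lies in $H_z$.

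**Lemma 14.** *For every path $P_1,\dots,P_m$ in the component,*
$$P_1\cdots P_m\subseteq\overline{P_1\,y_{P_1}\,G\,x_{P_m}\,P_m}.$$

*Proof.* Abbreviate $x_{P_i}$ and $y_{P_i}$ to $x_i$ and $y_i$. For $(a_1,\dots,a_m)\in P_1\times\cdots\times P_m$, put
$$g_i=x_ia_iy_i,\qquad g_i'=x_ia_ia_{i+1}y_{i+1}.$$
Let $U$ be the set of tuples for which all $g_i$ and all $a_ia_{i+1}$ have rank $r$. Each of these conditions is open. Each is also satisfiable: $x_iP_iy_i$ contains $z^3$, and $P_i\to P_{i+1}$ is an edge. So $U$ is open and dense.

On $U$ the matrices $g_i'$ have rank $r$ too, by Frobenius's inequality. Thus $g_i$ and $g'_i$ take values in $H_z$. Tuples of images of words are dense in $U$ and give values in $\varphi(V)$. Hence $g_i,g_i'\in G$ throughout $U$.

Fix a tuple in $U$, and let $g_i^{-1}$ denote the inverse in $G$. Since $a_iy_i$ and $a_i$ both have rank $r$, we can write $a_i=a_iy_ic$ for some matrix $c$. The identity of $G$ is a right identity for $z$, and hence for $y_i$. Therefore
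$$a_iy_i\,g_i^{-1}\,x_ia_i=a_iy_i\,g_i^{-1}g_i\,c=a_iy_ic=a_i.$$
Substituting this expression for every factor gives
$$a_1\cdots a_m=a_1y_1\,\bigl(g_1^{-1}g_1'\,g_2^{-1}g_2'\cdots g_{m-1}'\,g_m^{-1}\bigr)\,x_ma_m,$$
and the product in parentheses lies in $G$. The lemma follows because $U$ is dense. ∎

By Proposition 12, $\overline G$ is a finite union of pattern varieties. The same is then true of the right-hand side in Lemma 14. That set is contained in $S(\mathcal B)$ and depends only on the two ends of the path. This proves Proposition 13. ∎

### 6.3 The Induction on Rank

**Theorem 15.** *For every morphism $\varphi:\Sigma^*\to M_N(\Omega)$, each irreducible component of $\overline{\varphi(\Sigma^*)}$ is a pattern variety.*

*Proof.* We show that $S(\mathcal B)$ is a finite union of pattern varieties, for every finite set $\mathcal B$ of pattern varieties. The theorem follows by taking the singletons $\{\varphi(a)\}$ for $a\in\Sigma$, and adding $\{I\}$ for the empty word.

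We use induction on the largest rank $r$ of a member of $\mathcal B$. The claim is clear if $\mathcal B$ is empty or $r=0$. Otherwise let $\mathcal A$ be the finite set of pattern varieties given by Proposition 13.

Call a sequence of members of $\mathcal B$ a *drop* if it is either a single member of rank less than $r$, or a pair of vertices $P,Q$ with no edge $P\to Q$. Let $\mathcal D$ consist of all sets $\overline{ADA'}$, where $D$ is the product of a drop and $A,A'\in\mathcal A\cup\{\{I\}\}$. Then $\mathcal D$ is a finite set of pattern varieties of rank less than $r$, all contained in $S(\mathcal B)$. We claim that
$$S(\mathcal B)=\bigcup\mathcal A\ \cup\ S(\mathcal D).$$

The right-hand side is closed and contained in $S(\mathcal B)$. For the converse, consider a nonempty sequence of members of $\mathcal B$.

If the sequence contains no drop, then it is a path, and its product lies in $\bigcup\mathcal A$.

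Otherwise, cut the sequence immediately after the first completed drop, and repeat on what is left. Each piece so obtained is a path, possibly empty, followed by a drop. The final remainder is a path or is empty, and we attach it to the last piece. The product of every piece is now covered by members of $\mathcal D$. So the product of the whole sequence lies in $S(\mathcal D)$.

This proves the claim. The induction hypothesis applied to $\mathcal D$ completes the proof. ∎

## 7 Conclusion

We have extended the Hadamard quotient theorem and the $d$-th root theorem from linear recurrence sequences to rational series, and hence to $k$-regular sequences. In both cases finitely many dense patterns confine the relevant functions to a finite-dimensional space, and Zariski density transfers the resulting relations to all words.

We have not bounded the size of the automaton for a quotient or root, nor the running time of the procedures in Corollary 11. Such bounds would follow from quantitative information on the patterns in Theorem 15.

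We also leave open the noncommutative form of the theorem of Ferretti and Zannier [13]. Suppose that a monic polynomial with rational series as coefficients has a rational root at every word. Must it have a root that is a rational series? Our proof of Theorem 8 uses the fact that $Y^d-f$ splits completely as soon as it has one root, so a further idea is needed.
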